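\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[left=3.2cm,right=3.2cm,bottom=3cm,top=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{nrmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Otwo}{\mathcal{O}_2}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}

\title[Nuclearity is an elementary invariant of exact C*-algebras]{Nuclearity is an elementary invariant\\ of exact C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

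\begin{document}

\begin{abstract}
We prove that every elementary embedding of an exact C*-algebra into an ultraproduct of C*-algebras is locally liftable. From this we deduce: (1) an exact C*-algebra that is elementarily equivalent to a nuclear one is itself nuclear; (2) the Cuntz algebra $\Otwo$ is the only separable exact model of its theory, which answers a question of Goldbring and Sinclair; (3) no infinite-dimensional pseudomatricial C*-algebra is exact, which answers a question of Hardy; and (4) quasidiagonality and the existence of an amenable trace are elementary invariants of unital exact C*-algebras.
\end{abstract}

\maketitle

\section{Introduction}

The Cuntz algebra $\Otwo$ is the universal C*-algebra generated by two isometries whose range projections add up to $1$. It is nuclear, and by Kirchberg's embedding theorem \cite{KP} its subalgebras are precisely the separable exact C*-algebras.

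It is known that $\Otwo$ is the prime model and the only separable nuclear model of its theory. Goldbring and Sinclair asked in \cite{GS} whether this theory has an exact model that is not nuclear. Goldbring and Lupini returned to the question in \cite[\S 4.5]{GL}, after showing that the Gurarij operator system also has a theory with a single separable nuclear model.

The question is a test case of a general problem. Neither nuclearity nor exactness is axiomatizable, so it is unclear whether first-order logic can tell the two apart. Algebras that are not elementarily equivalent to nuclear ones are constructed in \cite[Chapter 7]{FHL}, but the proofs use special features of the examples, such as a trace whose von Neumann algebra lacks property Gamma. We show that no special feature is needed: the theory of an exact C*-algebra always determines whether it is nuclear.

Call a subalgebra $B$ of an ultraproduct $\prod_\cU A_k$ \emph{locally liftable} if, for every finite-dimensional subspace $E\subset B$, there are complete contractions $\phi_k:E\to A_k$ such that $(\phi_k(a))$ is a representative sequence of $a$ for all $a\in E$. An embedding is locally liftable if its range is. Our results are collected in the following theorem.

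\begin{thm}\label{Theorem:main}
Suppose that $B$ is an exact C*-algebra.
\begin{enumerate}
\item Every elementary embedding of $B$ into an ultraproduct of C*-algebras is locally liftable.
\item If $B$ is elementarily equivalent to a nuclear C*-algebra, or just to an ultraproduct of C*-algebras with the weak expectation property, then $B$ is nuclear.
\item If $B$ is separable and elementarily equivalent to $\Otwo$, then $B\cong\Otwo$.
\item If $B$ is elementarily equivalent to an ultraproduct of matrix algebras, then $B$ is finite-dimensional.
\item If $B$ is unital and elementarily equivalent to a C*-algebra that is quasidiagonal (resp.\ has an amenable trace), then $B$ is quasidiagonal (resp.\ has an amenable trace).
\end{enumerate}
\end{thm}

Item (3) answers the question of Goldbring and Sinclair, and item (4) answers a question of Hardy \cite{Hardy}. Everything follows from (1), in which nothing is assumed about the factors of the ultraproduct. Lifting also drives the results of \cite[\S 4]{GL}. There the lifts exist because the domain is a limit of matrix algebras, whereas here they must be extracted from elementarity.

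The proof of (1) builds on the recent negative solution of Kirchberg's embedding problem by OpenAI \cite{OAI}. That work combines the property (T) group $\Gamma=\Z^3\rtimes\SL_3(\Z)$, induction along its self-embedding of index $8$, and Wassermann's method \cite{Was}. We adapt this mechanism in \S\ref{Subsection:beta} and \S\ref{Subsection:towers}. The relations used in \cite{OAI} cannot be realized in ultrapowers of nuclear algebras, so they do not separate the models of a nuclear theory. We work instead with finite \emph{towers} of induced representations, which live in cones over matrix algebras.

In an exact algebra, the top of an approximate tower must approximately contain a finite-dimensional representation of $\Gamma$. The main new step is to show that any failure of local liftability gives a first-order condition which forbids this. The condition is satisfied by suitable towers in the factors of the ultraproduct, so by elementarity it is approximately satisfied in $B$, and then $B$ is not exact.

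Our references for continuous logic are \cite{BBHU,FHL}, and for approximation properties \cite{BO}. Section 2 contains background material, Section 3 studies towers, Section 4 proves (1), and Section 5 derives the other items.

\section{Preliminaries}

\subsection{Exactness and definable predicates}

C*-algebras need not be unital or separable, and ultrafilters may live on any index set. We write $(a_k)^\bullet$ for the element of $\prod_\cU A_k$ represented by $(a_k)$, and ``almost all'' refers to $\cU$. The symbol $\otimes$ denotes the minimal tensor product, and \emph{cpc} stands for ``completely positive and contractive''. Maps are applied to tuples entrywise, and the norm of a finite tuple is the largest norm of an entry.

For $b\in M_n$, let $\bar b$ be its entrywise conjugate. Let $\tau_n$ be the normalized trace of $M_n$ and set $\zeta_n=n^{-1/2}\sum_i e_i\otimes e_i\in\CC^n\otimes\CC^n$. Then
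\begin{equation}\label{Equation:trace}
\langle (X\otimes\bar b)\zeta_n,\zeta_n\rangle=\tau_n(Xb^*)\qquad (X,b\in M_n).
\end{equation}

We use exactness in the following form, due to Kirchberg.

\begin{fact}[{\cite[Theorem 3.9.1]{BO}}]\label{Fact:exact}
Suppose that $B\subset B(H)$ is exact, $u$ is a finite tuple in $B$, and $\varepsilon>0$. Then there are $q\in\mathbb N$ and cpc maps $\Phi_0:B\to M_q$ and $\Psi_0:M_q\to B(H)$ with $\|\Psi_0(\Phi_0(u))-u\|<\varepsilon$.
\end{fact}

A \emph{definable predicate} is a limit of formulas, uniformly over the unit balls of all C*-algebras. Definable predicates satisfy \L o\'s's theorem and are preserved by elementary embeddings. We write $B\preceq C$ for an elementary inclusion.

\begin{fact}[{\cite{BBHU,FHL}, \cite[Appendix C]{GS}}]\label{Fact:logic}
\
\begin{enumerate}
\item If $B$ is elementarily equivalent to $C$, then $B$ embeds elementarily into an ultrapower of $C$.
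\item If $B\preceq C$, then $C$ embeds into an ultrapower of $B$ by a map that is diagonal on $B$.
\item The matrix norms are definable predicates. Hence $B\preceq C$ implies $M_n(B)\preceq M_n(C)$.
\end{enumerate}
\end{fact}

Given a finite tuple $y$ in $M_q$ and a tuple $z$ of the same length in a C*-algebra $A$, set
\[
D_y(z)=\inf\{\|z-\Psi(y)\| : \Psi:M_q\to A\text{ is cpc}\}.
\]
This is a $1$-Lipschitz definable predicate; compare \cite[\S 5.8]{FHL}. Indeed, by Choi's theorem the completely positive maps $M_q\to A$ are the maps $\Psi_b(e_{ij})=\sum_{l=1}^q b_{li}^*b_{lj}$, and the $b_{li}$ are contractions when $\Psi_b$ is contractive. So one may take the infimum over $b$ in the unit ball, with $\Psi=\Psi_b/\max\{1,\|\Psi_b(1)\|\}$.

\subsection{Pure matrix states}

By a \emph{pure matrix state} of $A$ we mean a map $\Phi=V^*\sigma(\cdot)V:A\to M_n$, where $\sigma:A\to B(H)$ is an irreducible representation and $V:\CC^n\to H$ is an isometry. Let $CM_n=C_0((0,1],M_n)$, and let $\bt$ be the identity function on $(0,1]$. We need a matrix form of the excision theorem of Akemann, Anderson, and Pedersen.

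\begin{lemma}\label{Lemma:excision}
Suppose that $\Phi:A\to M_n$ is a pure matrix state, $F\subset A$ is finite, and $\varepsilon>0$. Then there are a contraction $v\in A$ and a $*$-homomorphism $\iota:CM_n\to A$ such that $\Phi(\iota(f))=f(1)$ for $f\in CM_n$ and
\[
\|v^*av-\iota(\bt\,\Phi(a))\|<\varepsilon\qquad(a\in F).
\]
\end{lemma}

\begin{proof}
On the subalgebra of those $a$ for which $\sigma(a)$ commutes with $VV^*$, the map $\Phi$ is a $*$-homomorphism. It is onto $M_n$ by Kadison's transitivity theorem. Since $CM_n$ is projective \cite[Theorem 10.2.1]{Lor}, there is a $*$-homomorphism $\iota_0$ from $CM_n$ into this subalgebra with $\Phi(\iota_0(f))=f(1)$.

Let $E$ be the hereditary subalgebra of $A$ generated by $\iota_0(\bt e_{11})$, and let $d_0=\iota_0(\bt 1)$. The partial isometries in the polar decompositions of the elements $\iota_0(\bt e_{i1})$ identify $\overline{d_0Ad_0}$ with $M_n(E)$. They carry $Ve_1$ to $Ve_i$, so $\Phi=\id\otimes\varphi$ on $M_n(E)$, where $\varphi$ is the vector state of $Ve_1$ on $E$. This state is pure because $E$ is hereditary.

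For $a\in F$ write $d_0ad_0=[a_{ij}]$, so that $\Phi(a)=\Phi(d_0ad_0)=[\varphi(a_{ij})]$. By \cite[Proposition 2.2]{AAP} there is a positive contraction $d\in E$ with $\varphi(d)=1$ and $\|da_{ij}d-\varphi(a_{ij})d^2\|<\varepsilon/n^2$ for all these entries. Take $v=d_0(1\otimes d)$, and define $\iota(fX)=X\otimes f(d^2)$ for $f\in C_0(0,1]$ and $X\in M_n$.
\end{proof}

\subsection{The group \texorpdfstring{$\Gamma$}{Gamma}}

The group $\Gamma=\Z^3\rtimes\SL_3(\Z)$ has property (T) \cite[\S 1.7]{BHV}. Consequently, for every $\lambda\in(0,\frac12]$ there is a finitely supported probability measure $\mu$ on $\Gamma$ such that
\begin{equation}\label{Equation:gap}
P\leq\sum_g\mu(g)\sigma(g)\leq P+\lambda(1-P)
\end{equation}
for every unitary representation $\sigma$, where $P$ is the projection onto the invariant vectors. A high convolution power of a lazy symmetric generating measure will do. If $\pi$ is irreducible of dimension $n$ and $\sigma=\pi\otimes\bar\pi$, then $P$ is the projection onto $\CC\zeta_n$.

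The endomorphism $\theta(v,T)=(2v,T)$ of $\Gamma$ is injective, and its range has index $8$. Choose left coset representatives $\gamma_1,\ldots,\gamma_8\in\Z^3$. For $g\in\Gamma$ and $1\leq p\leq 8$, define $gp\in\{1,\ldots,8\}$ and $g[p]\in\Gamma$ by $g\gamma_p=\gamma_{gp}\theta(g[p])$. If $\pi$ is a representation of $\Gamma$, then the representation induced from $\pi\circ\theta^{-1}$ is
\[
(\Ind\pi)(g)=\sum_{p=1}^8 e_{gp,p}\otimes\pi(g[p]).
\]

Let $\pi_1$ be the representation of $\Gamma$ on the functions on the seven characters of $\Z^3$ of order $2$, where $\Z^3$ acts by multiplication and $\SL_3(\Z)$ by permutation. Set $\pi_{j+1}=\Ind\pi_j$. Then $\pi_j$ has dimension
\[
n_j=7\cdot 8^{j-1}.
\]
On the subgroup $\Z^3$, induction replaces each character by its eight square roots. Hence the restriction of $\pi_j$ to $\Z^3$ is the sum of the characters of order exactly $2^j$, each occurring once. These are permuted transitively by $\SL_3(\Z)$, so \emph{every $\pi_j$ is irreducible}.

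\section{Detecting representations of \texorpdfstring{$\Gamma$}{Gamma}}

Throughout this section we fix $\lambda$ and $\mu$ as in \eqref{Equation:gap}. Representations denoted by $\pi$ are unitary and finite-dimensional.

\subsection{The predicates \texorpdfstring{$\beta$}{beta}}\label{Subsection:beta}

For a family $x=(x_g)_{g\in\Gamma}$ in $A$ and a representation $\pi$ of dimension $n$, set
\[
S(x,\pi)=\sum_g\mu(g)\,x_g\otimes\bar\pi(g),\qquad \beta(x,\pi)=\|(\re S(x,\pi))_+\|.
\]
Equivalently, $\beta(x,\pi)$ is the maximum of $\re\varphi(S(x,\pi))$ over positive functionals $\varphi$ on $A\otimes M_n$ of norm at most $1$. One should read $\beta(x,\pi)\approx1$ as saying that $x$ approximately contains $\pi$.

The function $\beta(\cdot,\pi)$ is a definable predicate in finitely many of the $x_g$. It is subadditive and $1$-Lipschitz, and it does not increase under cpc maps. If $\beta(x,\pi)>0$, the maximum is attained at a pure state, that is, at a vector of $H\otimes\CC^n$ for some irreducible representation of $A$ on $H$. Therefore
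\begin{equation}\label{Equation:attained}
\beta(x,\pi)=\beta(\Phi(x),\pi)\quad\text{for some pure matrix state }\Phi.
\end{equation}

The next lemma is a form of Wassermann's argument \cite{Was}. A similar statement for unitaries in nuclear algebras is in \cite{OAI}.

\begin{lemma}\label{Lemma:decay}
If $x$ is a family of contractions in an exact C*-algebra, then $\limsup_j\beta(x,\pi_j)\leq\sqrt\lambda$.
\end{lemma}

\begin{proof}
By Fact \ref{Fact:exact} and the properties of $\beta$, we may assume that $x$ lies in $M_q$. Let $\pi$ be irreducible of dimension $n$. Regard a unit vector $\xi\in\CC^q\otimes\CC^n$ as a $q\times n$ matrix, so that $(x_g\otimes\bar\pi(g))\xi=x_g\xi\pi(g)^*$. Let $\xi=Vh$ be its polar decomposition. For the Hilbert--Schmidt inner product,
\[
\langle x_g\xi\pi(g)^*,\xi\rangle=\langle h^{1/2}V^*x_gVh^{1/2},\,h^{1/2}\pi(g)h^{1/2}\rangle .
\]
The first vector on the right has norm at most $\|h\|_2=1$. The second has squared norm $\langle\pi(g)h\pi(g)^*,h\rangle$. By the Cauchy--Schwarz inequality and \eqref{Equation:gap},
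\[
|\langle S(x,\pi)\xi,\xi\rangle|^2\leq\sum_g\mu(g)\langle\pi(g)h\pi(g)^*,h\rangle\leq\lambda+\frac{(\Tr h)^2}{n}\leq\lambda+\frac qn,
\]
since $h$ has rank at most $q$.
\end{proof}

\subsection{The predicate \texorpdfstring{$\rho$}{rho}}

A formula cannot quantify over representations of all dimensions. We therefore replace the predicates $\beta(\cdot,\pi)$ by a single one, a variant of the row-plus-column norm of Haagerup and Pisier \cite{HP}. (Ozawa used that norm to study ultrapowers; see \cite[\S 4]{GS2}.) For a family $w$ of contractions in $A$, set
\[
\rho(w)=\inf_{a_g\in A}\Big\|2\sum_g\mu(g)\big(a_ga_g^*+(w_g-a_g)^*(w_g-a_g)\big)\Big\|^{1/2}.
\]
The choice $a=w/2$ shows that $\rho(w)\leq1$. So only those $a$ with $\mu(g)\|a_g\|^2\leq1$ matter, and $\rho$ is a definable predicate. Part (2) of the next lemma rests on the inequality between the harmonic and geometric means of two positive forms; compare \cite{PW}.

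\begin{lemma}\label{Lemma:rho}
Suppose that $\pi$ has dimension $n$ and $w$ is a family of contractions in $A$.
\begin{enumerate}
\item $\beta(w,\pi)\leq\rho(w)$.
\item If $w=\Theta\circ\pi$ for a cpc map $\Theta:M_n\to A$, then $\rho(w)^2\leq\beta(w,\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a state $\varphi$ of $A\otimes M_n$ and a decomposition $w_g=a_g+b_g$, we have
\[
|\varphi(w_g\otimes\bar\pi(g))|\leq\varphi(a_ga_g^*\otimes1)^{1/2}+\varphi(b_g^*b_g\otimes 1)^{1/2}.
\]
Averaging over $\mu$ and applying Cauchy--Schwarz gives (1).

In (2), the element $S(w,\pi)=(\Theta\otimes\id)(S(\pi,\pi))$ is positive by \eqref{Equation:gap}, so its norm is $\beta(w,\pi)$. Consider
\[
Q(\varphi,a)=2\sum_g\mu(g)\,\varphi\big(a_ga_g^*+(w_g-a_g)^*(w_g-a_g)\big).
\]
This function is convex in $a$, and it is affine and continuous in $\varphi$ on the weak* compact set of positive functionals on $A$ of norm at most $1$. By the minimax theorem \cite{Fan}, it suffices to prove $\inf_aQ(\varphi,a)\leq\|S(w,\pi)\|$ for each state $\varphi$. By Kaplansky's density theorem, we may allow $a_g\in A^{**}$.

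Let $p\in A^{**}$ be the support of $\varphi$, let $\mathcal M=pA^{**}p$, and let $z_g=pw_gp$. Represent $\mathcal M$ on the GNS space of the faithful state $\varphi$, with cyclic vector $\xi$, modular operator $\Delta$, and modular conjugation $J$. For $a_g=(1-p)w_g+c$ with $c\in\mathcal M$, we get
\[
\varphi\big(a_ga_g^*+(w_g-a_g)^*(w_g-a_g)\big)=\|\Delta^{1/2}c\xi\|^2+\|z_g\xi-c\xi\|^2 .
\]
Since $\mathcal M\xi$ is a core for $\Delta^{1/2}$, we can let $c\xi$ tend to $(1+\Delta)^{-1}z_g\xi$ in the graph norm. The right-hand side then tends to
\[
\langle\Delta(1+\Delta)^{-1}z_g\xi,z_g\xi\rangle\leq\tfrac12\langle\Delta^{1/2}z_g\xi,z_g\xi\rangle=\tfrac12\langle z_gJz_gJ\xi,\xi\rangle .
\]
Thus $\inf_aQ(\varphi,a)\leq\|\sum_g\mu(g)z_gJz_gJ\|$.

The maps $a\mapsto pap$ on $A$ and $b\mapsto Jp\Theta(\bar b)pJ$ on $M_n$ are cpc and have commuting ranges. Their product is therefore a cpc map on $A\otimes M_n$ \cite[Theorem 3.5.3]{BO}. It sends $S(w,\pi)$ to $\sum_g\mu(g)z_gJz_gJ$, which finishes the proof.
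\end{proof}

It follows that a cpc map which almost preserves $\rho$ on an irreducible representation almost preserves all tracial correlations in the matrix algebra. The error does not depend on the dimension.

\begin{lemma}\label{Lemma:rigid}
Suppose that $\pi$ is irreducible of dimension $n$, that $0<\delta\leq\frac18$, and that $\Theta:M_n\to A$ is a cpc map with $\rho(\Theta\circ\pi)\geq1-2\delta$. Then, for all $Z\in M_n\otimes M_n$,
\[
\|(\Theta\otimes\id)(Z)\|\geq|\langle Z\zeta_n,\zeta_n\rangle|-9\sqrt\delta\,\|Z\| .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Lemma:rho}(2), there is a state $\varphi$ of $A\otimes M_n$ such that $\omega=\varphi\circ(\Theta\otimes\id)$ satisfies $\omega(S(\pi,\pi))\geq1-4\delta$. Let $P$ be the projection onto $\CC\zeta_n$. Since $S(\pi,\pi)\leq\frac12(1+P)$ and $\omega(1)\leq1$, we obtain $\omega(P)\geq1-8\delta$ and $\omega(1-P)\leq8\delta$. Write
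\[
Z=\langle Z\zeta_n,\zeta_n\rangle P+(1-P)Z+PZ(1-P).
\]
Then Cauchy--Schwarz gives $|\omega(Z)-\langle Z\zeta_n,\zeta_n\rangle|\leq(8\delta+2\sqrt{8\delta})\|Z\|\leq9\sqrt\delta\|Z\|$.
\end{proof}

\subsection{Towers}\label{Subsection:towers}

A \emph{tower} in $A$ is a triple $(x,w,s)$ of families of contractions $(x_g)_{g\in\Gamma}$, $(w_g)_{g\in\Gamma}$, $(s_p)_{1\leq p\leq8}$ satisfying the following relations, where $h$ denotes the entry of $x$ at the identity of $\Gamma$:
\begin{equation}\label{Equation:tower}
x_g^*=x_{g^{-1}},\qquad x_gx_{g'}=hx_{gg'},\qquad s_p^*s_p=h^2,\qquad (x_g+w_g)s_ph=s_{gp}x_{g[p]} .
\end{equation}
We call $w$ the \emph{top} of the tower. Informally, the relations say that $x+w$ contains $\Ind x$. Enumerate these countably many relations. A triple of families of contractions is an \emph{$m$-approximate tower} if it satisfies the first $m$ of them up to $1/m$ in norm.

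\begin{lemma}\label{Lemma:finite}
Suppose that $r\geq2$, $L\geq n_1+\cdots+n_r$, and $0<\eta<1$. View $M_{n_r}$ as the upper left corner of $M_L$. Then there are a tower $(x,w,s)$ in $CM_L$ and a positive contraction $f\in C_0(0,1]$ supported in $[1-\eta,1]$ such that $w_g=f\pi_r(g)$ and $\beta(x(1),\pi_1)=1$.
\end{lemma}

\begin{proof}
Let $\pi_1,\ldots,\pi_r$ act on orthogonal subspaces $H_1,\ldots,H_r$ of $\CC^L$, with $H_r=\CC^{n_r}$. Recall that $H_{j+1}\cong\CC^8\otimes H_j$, and let $V_{p,j}$ be the partial isometry $\xi\mapsto e_p\otimes\xi$ from $H_j$ into $H_{j+1}$. Then $\pi_{j+1}(g)V_{p,j}=V_{gp,j}\pi_j(g[p])$.

Choose positive contractions $f_1,\ldots,f_r\in C_0(0,1]$ supported in $[1-\eta,1]$, with $f_j(1)=1$ and $f_{j+1}f_j=f_j$. Set $f=f_r$ and
\[
x_g=\sum_{j<r}f_j\pi_j(g),\qquad w_g=f_r\pi_r(g),\qquad s_p=\sum_{j<r}f_jV_{p,j}.
\]
The first three relations are clear. Both sides of the fourth equal $\sum_{j<r}f_j^2V_{gp,j}\pi_j(g[p])$. Finally, $x(1)$ has $\pi_1$ as a direct summand.
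\end{proof}

In an approximate tower the spectral gap prevents errors from accumulating, as it does in \cite{OAI}.

\begin{lemma}\label{Lemma:step}
For every $\varepsilon>\lambda$ there is $m$ such that, for every $m$-approximate tower $(x,w,s)$ in any C*-algebra and every $\pi$,
\[
\beta(x,\pi)\geq\varepsilon\quad\Longrightarrow\quad\beta(x+w,\Ind\pi)\geq1-\varepsilon .
\]
\end{lemma}

\begin{proof}
Suppose not. For each $m$ choose a counterexample $(x^m,w^m,s^m)$, $\pi^m$ in an algebra $A_m$, which we may take to be unital. Represent a nonprincipal ultraproduct of the algebras $A_m\otimes M_{\dim\pi^m}$ faithfully and unitally on a Hilbert space $H$. It contains the tower $(x,w,s)$ given by $x_g=(x^m_g\otimes1)^\bullet$ and so on. It also contains the unitary representation $U(g)=(1\otimes\bar\pi^m(g))^\bullet$, which commutes with the tower. Set
\[
T(g)=\sum_pe_{gp,p}\otimes(x_g+w_g)U(g[p]).
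\]
The choice of the counterexamples gives
\begin{equation}\label{Equation:counter}
\Big\|\sum_g\mu(g)x_gU(g)\Big\|\geq\varepsilon,\qquad\Big\|\Big(\re\sum_g\mu(g)T(g)\Big)_+\Big\|\leq1-\varepsilon .
\end{equation}

By \eqref{Equation:tower}, $h$ is self-adjoint and commutes with each $x_g$, and $x_g^*x_g=x_gx_g^*=h^2$. Let $K=\overline{hH}$. The formulas $\sigma(g)h\xi=x_g\xi$ and $V_ph\xi=s_p\xi$ define isometries $\sigma(g):K\to K$ and $V_p:K\to H$. The space $K$ is $U$-invariant, and these isometries commute with $U$. Testing on the dense subspace $h^2H$ of $K$, the relations give
\[
\sigma(g)\sigma(g')=\sigma(gg'),\qquad(x_g+w_g)V_p=V_{gp}\sigma(g[p]).
\]
Thus $g\mapsto\sigma(g)U(g)$ is a unitary representation on $K$. Since $x_gU(g)=\sigma(g)U(g)h$ and $\varepsilon>\lambda$, it has a nonzero invariant vector $\xi$, by \eqref{Equation:gap} and the first inequality in \eqref{Equation:counter}. For the nonzero vector $\xi'=\sum_pe_p\otimes V_p\xi$ we then have
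\[
T(g)\xi'=\sum_pe_{gp}\otimes V_{gp}\,\sigma(g[p])U(g[p])\xi=\xi'\qquad(g\in\Gamma).
\]
This contradicts the second inequality in \eqref{Equation:counter}.
\end{proof}

\begin{cor}\label{Corollary:top}
Suppose that $\varepsilon>\sqrt\lambda$ and $m$ is as in Lemma \ref{Lemma:step}. If $(x,w,s)$ is an $m$-approximate tower in an exact C*-algebra and $\beta(x,\pi_1)\geq\varepsilon$, then $\beta(w,\pi_j)>1-2\varepsilon$ for some $j$.
\end{cor}

\begin{proof}
Otherwise, $\beta(x,\pi_j)\geq\varepsilon$ implies
\[
\beta(x,\pi_{j+1})\geq\beta(x+w,\pi_{j+1})-\beta(w,\pi_{j+1})\geq\varepsilon .
\]
So $\beta(x,\pi_j)\geq\varepsilon$ for all $j$, contradicting Lemma \ref{Lemma:decay}.
\end{proof}

\section{Exact elementary subalgebras are locally liftable}

Lemma \ref{Lemma:rigid} only controls traces, while local liftability is about operator norms. We begin by converting the latter into the former.

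\subsection{Tracial witnesses}

Call a vector of $H\otimes\CC^l$ \emph{flat} if it equals $(V\otimes W)\zeta_N$ for some $N$ and isometries $V:\CC^N\to H$ and $W:\CC^N\to\CC^l$. Flat vectors compute the norm of a positive tensor up to a logarithmic factor. The proof is a dyadic decomposition of the kind used in real interpolation; compare \cite{Pis}.

\begin{lemma}\label{Lemma:flat}
Suppose that $S=\sum_iu_i\otimes a_i$ is a positive operator on $H\otimes\CC^l$ with $\sum_i\|u_i\|\|a_i\|\leq M$, where $M\geq1$. If $\langle S\zeta,\zeta\rangle\leq\kappa$ for all flat $\zeta$, then
\[
\|S\|\leq8K\kappa+1,\qquad\text{where }K=\lceil\log_2M\rceil+2 .
\]
\end{lemma}

\begin{proof}
Let $\xi=\sum_\nu t_\nu\,e_\nu\otimes f_\nu$ be the Schmidt decomposition of a unit vector. For $j\geq0$, let $I_j=\{\nu:2^{-j-1}<t_\nu\leq2^{-j}\}$, and let $\xi_j$ be the part of the sum indexed by $I_j$. The vector $2^j\xi_j$ is a convex combination of vectors $\sum_{\nu\in I}e_\nu\otimes f_\nu$ with $I\subset I_j$. Hence
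\[
\|S^{1/2}\xi_j\|\leq2^{-j}(\kappa|I_j|)^{1/2}\leq2\kappa^{1/2}\|\xi_j\| .
\]
It follows that $\sum_{|j-j'|<K}|\langle S\xi_j,\xi_{j'}\rangle|\leq4\kappa(2K-1)$.

Next let $\eta_j=\sum_{j'\geq j+K}\xi_{j'}$. Its Schmidt coefficients are at most $2^{-j-K}$, so $|\langle S(e_\nu\otimes f_\nu),\eta_j\rangle|\leq2^{-j-K}M$ for every $\nu$. Therefore
\[
|\langle S\xi_j,\eta_j\rangle|\leq2^{-j-K}M\sum_{\nu\in I_j}t_\nu\leq2^{1-K}M\|\xi_j\|^2 .
\]
The pairs with $|j-j'|\geq K$ thus contribute at most $2^{2-K}M\leq1$ to $\langle S\xi,\xi\rangle$.
\end{proof}

\begin{prop}\label{Proposition:witness}
Suppose that $B\subset\prod_\cU A_k$ is not locally liftable, and let $\kappa>0$. Then there are $M\geq1$ and finitely many elements $u_i=(u_{k,i})^\bullet$ of $B$, with $\|u_{k,i}\|\leq1$, having the following property. For almost all $k$, there are $N\in\mathbb N$, a pure matrix state $\Phi:A_k\to M_N$, and matrices $b_i\in M_N$ such that
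\begin{equation}\label{Equation:witness}
\sum_i\|b_i\|\leq M,\qquad\Big\|\sum_iu_i\otimes\bar b_i\Big\|\leq1,\qquad\sum_i\tau_N(\Phi(u_{k,i})b_i^*)\geq\kappa .
\end{equation}
\end{prop}

\begin{proof}
Let $E\subset B$ be a finite-dimensional subspace with no completely contractive lift. Choose a basis $z_1,\ldots,z_d$ of $E$ with $z_j=(z_{k,j})^\bullet$ and $\|z_{k,j}\|\leq1$. Let $C\geq1$ bound the norms of the coordinate functionals, and define $\phi_k:E\to A_k$ by $\phi_k(z_j)=z_{k,j}$. If $\lim_\cU\|\phi_k\|_{cb}\leq1$, rescaling would give a completely contractive lift. So there is $\alpha>1$ with $\|\phi_k\|_{cb}>\alpha$ for almost all $k$.

Choose $m$ so large that $M=(dC)^{2m}$ satisfies
\[
\alpha^{2m}>8(\lceil\log_2M\rceil+2)\kappa+1 .
\]
Let $(u_i)$ list the $d^{2m}$ words $z_{j_1}^*z_{j_2}\cdots z_{j_{2m-1}}^*z_{j_{2m}}$, and let $(u_{k,i})$ list the same words in the $z_{k,j}$.

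Fix $k$ with $\|\phi_k\|_{cb}>\alpha$. There are matrices $a_j$ and an irreducible representation $\sigma$ of $A_k$ such that $\|\sum_jz_j\otimes a_j\|\leq1$ while $R=\sum_j\sigma(z_{k,j})\otimes a_j$ has norm greater than $\alpha$. The first inequality forces $\|a_j\|\leq C$. If $(a_i')$ lists the corresponding words in the $a_j$, then
\[
\sum_i\|a_i'\|\leq M,\qquad\Big\|\sum_iu_i\otimes a_i'\Big\|\leq1,\qquad\sum_i\sigma(u_{k,i})\otimes a_i'=(R^*R)^m .
\]
By Lemma \ref{Lemma:flat}, some flat vector $\zeta=(V\otimes W)\zeta_N$ satisfies $\langle(R^*R)^m\zeta,\zeta\rangle>\kappa$. Take $\Phi=V^*\sigma(\cdot)V$ and $\bar b_i=W^*a_i'W$, and apply \eqref{Equation:trace}.
\end{proof}

\subsection{The lifting theorem}

\begin{thm}\label{Theorem:lift}
If $B\preceq\prod_\cU A_k$ and $B$ is exact, then $B$ is locally liftable.
\end{thm}

\begin{proof}
Suppose that $B$ is not locally liftable. Apply Proposition \ref{Proposition:witness} with $\kappa=168$ to obtain $M$ and tuples $u=(u_i)$ and $u_k=(u_{k,i})$. To make room for towers, set $B'=M_{64}(B)$ and $A_k'=M_{64}(A_k)$, and place $u$ and $u_k$ in the upper left corner. Then $B'$ is exact, and $B'\preceq\prod_\cU A_k'$ by Fact \ref{Fact:logic}(3).

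Represent $B'$ faithfully on $H$. By Fact \ref{Fact:exact}, there are cpc maps $\Phi_0:B'\to M_q$ and $\Psi_0:M_q\to B(H)$ such that $y=\Phi_0(u)$ satisfies
\begin{equation}\label{Equation:y}
\|\Psi_0(y)-u\|<\frac1{4M}.
\end{equation}
Set $\delta=(9M)^{-2}$ and $\lambda=\delta^2/16$, and choose $\mu$ as in \eqref{Equation:gap}. Let $m$ be given by Lemma \ref{Lemma:step} for $\varepsilon=\delta/2$. None of these choices depends on $k$. Consider the definable predicate
\[
\chi(w,z)=\sup_{\|c\|\leq1}\min\Big\{\rho(c^*wc)-(1-2\delta),\ \frac1M-D_y(c^*zc)\Big\}.
\]
It is small when every compression that keeps $\rho(w)$ close to $1$ also keeps $z$ away from the cpc images of $y$.

\medskip
\noindent\textbf{Claim 1:} For almost all $k$, there are a tower $(x,w,s)$ in $A_k'$ and a contraction $v\in A_k'$ with $\beta(x,\pi_1)=1$ and $\chi(w,v^*u_kv)\leq\delta/2$.

\smallskip
\noindent\textbf{Proof of Claim 1:} Take $N$, $\Phi$, and $(b_i)$ as in \eqref{Equation:witness}. Let $r\geq2$ be least with $n_r\geq N$. Then $n_r\leq56N$, and $n_1+\cdots+n_r\leq\frac87n_r\leq64N$. Regard $M_N\subset M_{n_r}\subset M_{64N}$ as upper left corners. The map $\Phi'=\id\otimes\Phi:A_k'\to M_{64N}$ is a pure matrix state, and $X_i:=\Phi'(u_{k,i})=\Phi(u_{k,i})$ lies in $M_N$. By \eqref{Equation:trace} and \eqref{Equation:witness}, the element $Z=\sum_iX_i\otimes\bar b_i$ of $M_{n_r}\otimes M_{n_r}$ satisfies
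\[
\|Z\|\leq M,\qquad\langle Z\zeta_{n_r},\zeta_{n_r}\rangle\geq168N/n_r\geq3 .
\]

Apply Lemma \ref{Lemma:excision} to $\Phi'$ and $u_k$ with tolerance $\delta/4$, obtaining a contraction $v_0$ and $\iota:CM_{64N}\to A_k'$. Take the tower and the function $f$ of Lemma \ref{Lemma:finite} with $L=64N$ and $\eta=\delta/4$, and let $(x,w,s)$ be the image of that tower under $\iota$. Since $\Phi'\circ\iota$ is evaluation at $1$, we have $\beta(x,\pi_1)=1$. Set $v=v_0\,\iota(f^{1/2}1)$. As $\|\bt f-f\|\leq\delta/4$,
\begin{equation}\label{Equation:close}
\|v^*u_kv-\iota(fX)\|\leq\delta/2 .
\end{equation}

Let $c\in A_k'$ be a contraction. We must bound the minimum in the definition of $\chi$ by $\delta/2$, so we may assume that $\rho(c^*wc)\geq1-2\delta$. The map $\Theta(a)=c^*\iota(fa)c$ is cpc on $M_{n_r}$, and $c^*wc=\Theta\circ\pi_r$. Lemma \ref{Lemma:rigid} gives
\[
\Big\|\sum_i\Theta(X_i)\otimes\bar b_i\Big\|\geq3-9\sqrt\delta M=2 .
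\]
On the other hand, $y$ is a cpc image of $u$. So by \eqref{Equation:witness}, every cpc map $\Psi:M_q\to A_k'$ satisfies $\|\sum_i\Psi(y_i)\otimes\bar b_i\|\leq1$. Since $\sum_i\|b_i\|\leq M$, it follows that $D_y(\Theta(X))\geq1/M$. By \eqref{Equation:close}, $D_y(c^*v^*u_kvc)\geq1/M-\delta/2$. This proves Claim 1.

\medskip
We now apply \L o\'s's theorem and elementarity, with $u$ as a parameter. We obtain an $m$-approximate tower $(x,w,s)$ in $B'$ and a contraction $v\in B'$ such that
\begin{equation}\label{Equation:inB}
\beta(x,\pi_1)>\tfrac12,\qquad\chi^{B'}(w,v^*uv)<\delta .
\end{equation}
Only finitely many entries of the tower occur in these conditions, and we set the others equal to $0$. From here on, all predicates are evaluated in $B'$.

\medskip
\noindent\textbf{Claim 2:} $\beta(w,\pi)\leq1-\delta$ for every finite-dimensional representation $\pi$.

\smallskip
\noindent\textbf{Proof of Claim 2:} Suppose that $\beta(w,\pi)>1-\delta$, and write $z=v^*uv$. By \eqref{Equation:attained}, there is a pure matrix state $\Lambda:B'\to M_n$ with $\beta(\Lambda(w),\pi)>1-\delta+\eta$ for some $\eta\in(0,\frac1{4M})$. Apply Lemma \ref{Lemma:excision}, with tolerance $\eta$, to $\Lambda$, the entries of $z$, and the $w_g$ with $\mu(g)>0$. Call the resulting contraction $c$ and the resulting $*$-homomorphism $\iota$.

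Since $\Lambda(\iota(\bt a))=a$ for $a\in M_n$, we have $\|\Lambda(c^*w_gc)-\Lambda(w_g)\|<\eta$ whenever $\mu(g)>0$. By Lemma \ref{Lemma:rho}(1),
\[
\rho(c^*wc)\geq\beta(c^*wc,\pi)\geq\beta(\Lambda(c^*wc),\pi)>1-\delta .
\]
By Arveson's theorem, $a\mapsto\Lambda(v^*av)$ extends to a cpc map $\widetilde\Lambda:B(H)\to M_n$. Define a cpc map $\Psi:M_q\to B'$ by $\Psi(a)=\iota(\bt\,\widetilde\Lambda(\Psi_0(a)))$. By \eqref{Equation:y},
\[
D_y(c^*zc)\leq\|c^*zc-\iota(\bt\,\Lambda(z))\|+\|\iota(\bt\,\widetilde\Lambda(u))-\Psi(y)\|<\frac1{2M}.
\]
As $\frac1{2M}\geq\delta$, the element $c$ shows that $\chi(w,z)>\delta$. This contradicts \eqref{Equation:inB} and proves Claim 2.

\medskip
Finally, $B'$ is exact, $\delta/2>\sqrt\lambda$, and $\beta(x,\pi_1)\geq\delta/2$. So Corollary \ref{Corollary:top} gives $\beta(w,\pi_j)>1-\delta$ for some $j$, contradicting Claim 2.
\end{proof}

\section{Exact models}

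\subsection{Exact models of nuclear theories are nuclear}

Recall that $A$ has the \emph{weak expectation property} (WEP) if, whenever $A\subset C$, the inclusion $A\to A^{**}$ extends to a cpc map on $C$. Nuclear C*-algebras have the WEP.

\begin{fact}[{\cite{Kir}; see also \cite[\S 2.3, \S 3.6, Chapter 13]{BO}}]\label{Fact:WEP}
Let $\mathcal C=C^*(\mathbb F_\infty)$.
\begin{enumerate}
\item $A$ has the WEP if and only if $A\otimes_{\max}\mathcal C=A\otimes\mathcal C$.
\item An $\ell^\infty$-product of algebras with the WEP has the WEP.
\item If $B\subset C$ and the inclusion $B\to B^{**}$ extends to a cpc map on $C$, then $B\otimes_{\max}\mathcal C\to C\otimes_{\max}\mathcal C$ is isometric.
\item An exact C*-algebra with the WEP is nuclear.
\end{enumerate}
\end{fact}

\begin{thm}\label{Theorem:nuclear}
Suppose that $B$ is exact and elementarily equivalent to an ultraproduct of C*-algebras with the WEP. Then $B$ is nuclear.
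\end{thm}

\begin{proof}
An ultrapower of an ultraproduct is an ultraproduct of the same algebras. By Fact \ref{Fact:logic}(1), we may thus assume that $B\preceq C=\prod_\cU A_k$, where each $A_k$ has the WEP. Taking weak* limits defines a cpc map from any ultrapower of $B$ to $B^{**}$. So by Fact \ref{Fact:logic}(2), the inclusion $B\subset C$ satisfies the hypothesis of Fact \ref{Fact:WEP}(3).

Let $t=\sum_iz_i\otimes c_i$ be a finite sum with $z_i\in B$ and $c_i\in\mathcal C$. Theorem \ref{Theorem:lift} gives completely contractive lifts $\phi_k$ on the span of the $z_i$. Then $t$ is the image of $\tilde t=\sum_i(\phi_k(z_i))_k\otimes c_i$ under the map induced by the quotient $\prod_kA_k\to C$. By Fact \ref{Fact:WEP}(1)--(3),
\[
\|t\|_{B\otimes_{\max}\mathcal C}=\|t\|_{C\otimes_{\max}\mathcal C}\leq\|\tilde t\|_{\max}=\|\tilde t\|_{\min}=\sup_k\|(\phi_k\otimes\id)(t)\|_{\min}\leq\|t\|_{\min}.
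\]
Hence $B$ has the WEP, and it is nuclear by Fact \ref{Fact:WEP}(4).
\end{proof}

The models of the common theory of a class are the algebras elementarily equivalent to ultraproducts of its members. We thus have the following characterization.

\begin{cor}
A C*-algebra is nuclear if and only if it is exact and is a model of the common theory of all nuclear C*-algebras.
\end{cor}

\subsection{\texorpdfstring{$\Otwo$}{O2} is the only separable exact model of its theory}

\begin{thm}
If $B$ is separable, exact, and elementarily equivalent to $\Otwo$, then $B\cong\Otwo$.
\end{thm}

\begin{proof}
By Theorem \ref{Theorem:nuclear}, $B$ is nuclear, and we conclude as in \cite{GS}. Being unital, simple, and purely infinite is preserved by elementary equivalence, and so is $\Otwo$-stability among separable algebras \cite[\S 2.1]{GS}. Hence $B\cong B\otimes\Otwo$. By Kirchberg's theorem \cite{KP}, $B\otimes\Otwo\cong\Otwo$ for every unital, simple, separable, nuclear $B$.
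\end{proof}

\begin{nrmk}
If $A$ is any unital, simple, separable, exact algebra that is not nuclear, then $A\otimes\Otwo$ is simple, purely infinite, and $\Otwo$-stable, and it both contains and embeds into $\Otwo$. By Theorem \ref{Theorem:nuclear}, it nevertheless fails a first-order condition that holds in every nuclear C*-algebra.
\end{nrmk}

\subsection{Matricial approximation}

A C*-algebra is \emph{pseudomatricial} if it is elementarily equivalent to an ultraproduct of matrix algebras. Hardy \cite{Hardy} asked whether an infinite-dimensional one can be exact.

\begin{cor}
Every exact pseudomatricial C*-algebra is finite-dimensional.
\end{cor}

\begin{proof}
Such an algebra is nuclear by Theorem \ref{Theorem:nuclear}. By \cite[\S 7.2]{FHL}, no infinite-dimensional ultraproduct of matrix algebras is elementarily equivalent to a nuclear C*-algebra.
\end{proof}

A unital C*-algebra is \emph{quasidiagonal} if it has a net of unital completely positive maps into matrix algebras that is asymptotically multiplicative and asymptotically isometric. It has an \emph{amenable trace} if it has a net of such maps that is asymptotically multiplicative in the normalized Hilbert--Schmidt norm. In both cases, asymptotically unital cpc maps suffice.

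\begin{cor}\label{Corollary:QD}
Suppose that $B$ is unital, exact, and elementarily equivalent to $A$. If $A$ is quasidiagonal (resp.\ has an amenable trace), then so is (resp.\ so does) $B$.
\end{cor}

\begin{proof}
The algebra $A$ is unital, and we may assume that $B\preceq A^\cU$, with the same unit. Let $F\subset B$ be finite, and let $E$ be spanned by $1$, $F$, and the products of pairs from $F$. By Theorem \ref{Theorem:lift}, there is a complete contraction $E\to A$ that is as nearly unital, and as nearly multiplicative and isometric on $F$, as we wish. Compose it with a suitable map from the net for $A$. This gives a complete contraction $\psi:E\to M_n$ with $\|\psi(1)-1\|$ arbitrarily small and with the required approximation properties on $F$.

By \cite[Theorem B.7]{BO}, we can write $\psi=V^*\sigma(\cdot)W$ for a unital representation $\sigma$ of $B$ and contractions $V,W$. Then $\|V-W\|^2\leq2\|1-\psi(1)\|$. So the cpc map $V^*\sigma(\cdot)V:B\to M_n$ is arbitrarily close to $\psi$ on $E$.
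\end{proof}

This completes the proof of Theorem \ref{Theorem:main}.

\begin{nrmk}
Neither hypothesis of Theorem \ref{Theorem:lift} can be dropped. The exact algebra $C_r^*(\mathbb F_2)$ embeds unitally into $\prod_\cU M_n$ by \cite{HT}. It is not quasidiagonal, so by the proof of Corollary \ref{Corollary:QD} this embedding is not locally liftable; compare \cite[\S 4.3]{GL}. Also, $\prod_\cU M_n$ is an elementary subalgebra of itself and fails the WEP \cite[\S 4]{GS2}. By the proof of Theorem \ref{Theorem:nuclear}, it is not locally liftable.
\end{nrmk}

We end with two questions. In Theorem \ref{Theorem:nuclear} the conclusion concerns the exact algebra, and one can ask about the other one.

\begin{question}
If a C*-algebra with the WEP is elementarily equivalent to a nuclear C*-algebra, must it be nuclear?
\end{question}

For the second question, Theorem \ref{Theorem:nuclear} shows that only nuclear models need to be considered.

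\begin{question}
Is every strongly self-absorbing C*-algebra the only separable exact model of its theory?
\end{question}

\end{document}
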